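# The transcendental Morse inequality on compact complex threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Demailly–Păun conjecture in dimension three: on any compact complex threefold, a nef class α with α³ > 0 contains a Kähler current. For such classes this removes the Kähler hypothesis from Tosatti's transcendental Morse inequality. No special metric and no bound on Monge–Ampère masses is assumed. We also sharpen Tosatti's inequality, in every dimension, to the optimal bound in terms of three intersection numbers.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n\ge2$, with a Hermitian metric $\omega$. Classes are real Bott–Chern $(1,1)$-classes. A class is *nef* if it has a smooth representative $\ge-\delta\omega$ for every $\delta>0$. A *Kähler current* is a closed current $T\ge c\omega$ with $c>0$. The volume $\operatorname{Vol}(\alpha)$ is the supremum of $\int T_{ac}^n$ over the Kähler currents in $\alpha$, and is $0$ if there are none.

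Boucksom, Demailly, Păun and Peternell [BDPP, Conj. 10.1(ii)] conjectured that nef classes on any such $X$ satisfy
$$\operatorname{Vol}(\alpha-\beta)\ge\alpha^n-n\,\alpha^{n-1}\beta.\tag{1}$$
The case $\beta=0$ contains a conjecture of Demailly and Păun [DP, Conj. 0.8]: a nef class with $\alpha^n>0$ contains a Kähler current. In particular $X$ should then lie in Fujiki's class $\mathcal C$, that is, have a Kähler modification.

### Previous results

* Witt Nyström [WN1] proved (1) on projective manifolds. Tosatti [Tos] proved it on Kähler manifolds, hence in class $\mathcal C$.
* Liu, Ma, Marinescu and Qin [LMMQ] treat the stronger inequality $\operatorname{Vol}([u])\ge\int_{X(u,\le1)}u^n$, where $X(u,\le 1)$ is the locus where $u$ has index at most one. They prove it for projective manifolds and for threefolds in class $\mathcal C$, among other cases. They extend it to all of class $\mathcal C$ under a nonvanishing hypothesis, which they deduce from announced results. These theorems assume that $X$ is in class $\mathcal C$.
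* Without that assumption, the Demailly–Păun conjecture is known for surfaces [Buc, Lam]. Chiose [Chi] proved it when $dd^c\omega^k=0$ for all $k$. More generally, it holds under the *bounded mass property*, that $\int(\omega+dd^c\varphi)^n$ is bounded over all smooth $\omega$-psh $\varphi$ (Guedj–Lu [GL], Boucksom–Guedj–Lu [BGL]). Xia and Zhang [XZ] showed that this property can fail already in dimension three.

### New results

**Theorem A.** *Let $X$ be any compact complex threefold and $\alpha$ a nef class with $\alpha^3>0$. Then $\alpha$ contains a Kähler current, and $X$ is in class $\mathcal C$.*

To my knowledge this was open even for semipositive $\alpha$, which is the transcendental Grauert–Riemenschneider conjecture for threefolds.

**Theorem B.** *Let $\alpha,\beta$ be nef classes on $X$, and put $s_j=\alpha^{n-j}\beta^j$. Suppose either that $X$ is in class $\mathcal C$, or that $X$ is an arbitrary threefold and $\alpha^3>0$. Then*
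$$\operatorname{Vol}(\alpha-\beta)\ \ge\ s_0-ns_1\int_0^1\Big(1-\frac{s_2}{s_1}t\Big)_+^{n-1}dt\ \ge\ s_0-ns_1,\tag{2}$$
*where the subtracted term is $0$ if $s_1=0$. The second inequality is strict when $s_1,s_2>0$. For every triple of positive numbers with $s_0s_2\le s_1^2$, there is an example in which the volume equals the positive part of the middle term.*

Theorem A is the main result. Given it, Theorem B is a short deduction from the differentiability of the volume proved in [Tos]. Outside class $\mathcal C$, we do not treat $n\ge4$ or the degenerate case $\alpha^3\le0$ of (1).

### Method

In §3 we construct a singular metric on $T^*X$ whose curvature is controlled by a *closed* form. In §4 we show that masses grow only polynomially with the depth of the potential, even near an analytic set. This gives currents that are strictly positive off a very thin set. In §5 we regularize the singular metric using itself. The result is a regularization procedure whose loss of positivity is a closed form plus an exponentially small error. In §6 the polynomial gain beats the exponential error.

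**Conventions.** We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For a smooth real $(1,1)$-form $\Gamma$, not necessarily closed, a quasi-psh function $u$ is *$\Gamma$-psh* if $\Gamma+dd^cu\ge0$. Forms are pulled back to total spaces of bundles without change of notation.

A *Gauduchon form* is a smooth positive definite $dd^c$-closed $(n-1,n-1)$-form. It equals $\chi^{n-1}$ for a Hermitian metric $\chi$ (Michelsohn), and every conformal class contains such a metric (Gauduchon).

We use the following theorem.

**(MA)** Let $\chi$ be a Hermitian metric and $\mu$ a smooth positive volume form. There is a Hermitian metric $g=\chi+dd^c\varphi$ with $g^n=c\mu$ for some constant $c>0$ [TW]. For each $\lambda>0$ there is also one with $g^n=e^{\lambda\varphi}\mu$ [Che].

## 2. An inequality on arbitrary manifolds

In this section $Y$ is a compact complex manifold of dimension $n\ge2$, and $u$ is a smooth closed real $(1,1)$-form. The first lemma is the separation argument of [Lam], in the form given to it in [Tos].

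**Lemma 2.1.** *Let $\mathcal S$ be a weakly closed convex set of positive $(1,1)$-currents, stable under adding positive currents. Suppose that for each Gauduchon form $\Omega$ some $S\in\mathcal S$ satisfies $\int S\wedge\Omega\le\int u\wedge\Omega$. Then $\mathcal S$ contains a current in $[u]$.*

*Proof.* The affine space $\mathcal F$ of currents in $[u]$ is weakly closed, by Bott–Chern/Aeppli duality. Fix a Gauduchon form $\Omega_0$. On each open set $\{D:\int D\wedge\Omega_0<M\}$, the set $\mathcal S-\mathcal F$ agrees with $\mathcal S'-\mathcal F$, where $\mathcal S'\subset\mathcal S$ is a compact subset defined by a mass bound. Hence $\mathcal S-\mathcal F$ is closed.

If it misses $0$, there are a smooth form $\Omega$ and $c>0$ with $\int(S-T)\wedge\Omega\ge c$ for all $S\in\mathcal S$ and $T\in\mathcal F$. Varying $T$ gives $dd^c\Omega=0$. Adding positive currents to $S$ gives $\Omega\ge0$. For small $t>0$, the Gauduchon form $\Omega+t\Omega_0$ contradicts the hypothesis. ∎

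The next proposition is a pointwise version of the method of [Chi, Pop, Tos].

**Proposition 2.2.** *Let $\beta\ge0$ be a smooth $(1,1)$-form, not necessarily closed, with $u+\beta>0$. Suppose that*
$$\int_Y\big(g^n-n\,g^{n-1}\wedge\beta\big)\ge I>0$$
*for all Hermitian metrics $g=u+\beta+dd^cf$. Then for every smooth positive volume form $\mu$ of mass $I$, there is a positive current $T\in[u]$ with $T_{ac}^n\ge\mu$.*

*Proof.* The set $\mathcal S=\{S\ge0:S_{ac}^n\ge\mu\}$ is convex and weakly closed ([Bou, Prop. 2.1]; see [Tos]). Given a Gauduchon form $\Omega=\chi^{n-1}$, put $S=(\mu/\chi^n)^{1/n}\chi\in\mathcal S$. Scale $\Omega$ so that $\int S\wedge\Omega=nI$. By (MA), solve
$$g^n=c(\mu+\beta\wedge\Omega).$$

Work in a $g$-unitary frame. Let $B$ be the matrix of $\beta$, and define $A>0$ by $c\,h\wedge\Omega=\operatorname{tr}(Ah)\,g^n$ for all $(1,1)$-forms $h$. Let $a_1\ge\dots\ge a_n$ be the eigenvalues of $A$. Put $b=\operatorname{tr}(AB)$ and $m=c\mu/g^n$.

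Then $b+m=1$ and $\operatorname{tr}B\ge b/a_1$. Since $b(a_1+a_1^{-1}-2)\ge0$,
$$\operatorname{tr}A+\operatorname{tr}B-2b\ \ge\ ma_1+a_2+\dots+a_n\ \ge\ n(m\det A)^{1/n}.$$
Equivalently,
$$\operatorname{tr}A-b\ \ge\ n(m\det A)^{1/n}+(1-\operatorname{tr}B)-m.$$
The matrix $AS$ is scalar, so $n(m\det A)^{1/n}g^n=c^{1+1/n}S\wedge\Omega$. Multiply the inequality by $g^n/c$ and integrate:
$$\int u\wedge\Omega\ \ge\ I\,(nc^{1/n}+c^{-1}-1)\ \ge\ nI=\int S\wedge\Omega .$$
Lemma 2.1 now applies. ∎

## 3. A singular metric on the cotangent bundle

In §§3–6, $X$ and $\alpha$ are as in Theorem A. We fix a smooth $\theta\in\alpha$ and choose $\omega$ with $dd^c\omega^2=0$.

**Proposition 3.1.** *There are a smooth closed real $(1,1)$-form $\gamma_1$, a $\gamma_1$-psh function $w_1\le0$, a quasi-psh function $\psi\le0$, and seminorms $N_x$ on $T_x^*X$, such that $\log N$ is $\gamma_1$-psh on $T^*X$ and*
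$$e^{\psi}|\xi|\le N(\xi)\le\tfrac12|\xi|.$$

*Proof.* **Step 1: tame sheaves.** Call a torsion-free coherent sheaf *tame* if, off an analytic set of codimension at least two, it is a vector bundle with a Hermitian seminorm such that:

* the seminorm is definite almost everywhere;
* its logarithm is $\gamma$-psh on the total space, for some smooth closed form $\gamma$ on $X$.

Locally, absorb a potential of $\gamma$ and convolve the matrix of the seminorm. This gives smooth Griffiths seminegative metrics decreasing to it [BP, §3]. It follows that tensor products and exterior powers of tame sheaves, modulo torsion, are tame. Subsheaves of tame sheaves are tame, and so are line bundles. Duals of tame sheaves are therefore tame, because $\mathcal E^*=\Lambda^{\operatorname{rk}\mathcal E-1}\mathcal E\otimes(\det\mathcal E)^{-1}$ off codimension two.

It suffices to show that $F=T^*X\oplus\mathcal O$ is tame. Indeed, psh functions extend across codimension two, and convolution shows that the extension is still a Hermitian seminorm. After scaling, its restrictions to the two summands give $N$ and $e^{w_1}$. We take $e^\psi$ to be the product of the singular values of $N$. Then $\psi$ is quasi-psh, since it describes the induced seminorm on $\det T^*X$.

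**Step 2: a current on $\mathbb P(F)$.** Let $\pi:P\to X$ be the $\mathbb P^3$-bundle with $\pi_*\mathcal O(1)=F$. Let $\Xi$ be a curvature form of $\mathcal O(1)$ that is positive on the fibres. Choose $\beta=C\pi^*\omega$ with $\Xi+\frac12\beta>0$.

For $t>0$, nefness gives $\theta_t\in t\alpha$ such that $u=\Xi+\pi^*\theta_t$ satisfies $u+\beta>0$. If $v=u+dd^cf$ and $g=v+\beta$, then $\beta^4=0$ gives
$$g^6-6g^5\wedge\beta=v^6-15\,v^4\wedge\beta^2-40\,v^3\wedge\beta^3.$$
Since $dd^c\beta^2=dd^c\beta^3=0$, the integral of this form is independent of $f$. It equals $20t^3\alpha^3+O(t^2)$.

Fix a large $t$. Proposition 2.2 gives a positive current $T=\Xi+\pi^*\theta_t+dd^c\phi$ with $T_{ac}>0$ almost everywhere.

**Step 3: direct images.** Let $\mathcal I$ denote multiplier ideals, and put
$$\mathcal G_m=\pi_*\big(K_{P/X}(m)\otimes\mathcal I(m\phi)\big),\qquad \mathcal G'_m=\pi_*\big(K_{P/X}(m-1)\otimes\mathcal I(m\phi)\big)\subset\mathcal G_{m-1}.$$

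We use the positivity theorem for direct images ([BP], [PT], [HPS, Thm. 21.1]). Let $f$ be a projective surjective morphism of complex manifolds, and $(L,h)$ a line bundle with a semipositive singular metric. Then the fibrewise $L^2$ metric on $f_*(K_{\rm rel}\otimes L\otimes\mathcal I(h))$ is semipositive. That is, the dual metric is definite almost everywhere, and the logarithm of the length of each local holomorphic section of the dual is psh.

Apply this locally on $X$, using potentials of $\theta_t$. It shows that $\mathcal G_m^*$ is tame. Hence $\mathcal G_m$ and $\mathcal G'_m$ are tame. If $\mathcal G'_m\ne0$, multiplication embeds $F$ in $\mathcal Hom(\mathcal G'_m,\mathcal G_m)$, and so $F$ is tame.

**Step 4: $\mathcal G'_m\neq0$ for large $m$.** For almost every $x$, the restriction $\phi_x$ to $P_x\cong\mathbb P^3$ has two properties.

* By Fubini, $T_x=\Xi|_{P_x}+dd^c\phi_x$ is a positive current with $\int(T_x)_{ac}^3>0$.
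* For all $m$, $\operatorname{rk}\mathcal G'_m\ge h^0(\mathbb P^3,\mathcal O(m-5)\otimes\mathcal I(m\phi_x))$. This follows from generic flatness, base change, and the Ohsawa–Takegoshi inclusion $\mathcal I(m\phi_x)\subset\mathcal I(m\phi)\mathcal O_{P_x}$.

The volume formula of Darvas–Xia [DX, Thm. 1.1] and the monotonicity of non-pluripolar masses [WN2] give
$$\lim_{m\to\infty}\frac{6}{m^3}\,h^0\big(\mathbb P^3,\mathcal O(m)\otimes\mathcal I(m\phi_x)\big)\ \ge\ \int\langle T_x^3\rangle\ \ge\ \int(T_x)_{ac}^3>0 .$$
For each $m$, choose a quintic surface containing no associated subvariety of $\mathcal O/\mathcal I(m\phi_x)$. Vanishing on it imposes $O(m^2)$ conditions, and division by its equation preserves membership in $\mathcal I(m\phi_x)$. Thus $\mathcal G'_m\ne0$ for large $m$. ∎

## 4. Masses near an analytic set

Fix finitely many coordinate balls $U_i\Subset\tilde U_i$, with the $U_i$ covering $X$. We require the coordinates to extend to larger balls, on which $\omega\le dd^c|z|^2\le2\omega$. Write $\operatorname{av}(u;y,\rho)$ for the average of $u$ over the coordinate ball with centre $y\in\tilde U_i$ and radius $\rho\le\rho_0$, where $\rho_0$ is small and fixed.

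Skoda's uniform integrability theorem gives $a_0,C>0$ with $\int e^{-a_0\varphi}\omega^3\le C$ for all $(\theta+\omega)$-psh $\varphi$ with $\sup\varphi=0$. By Jensen's inequality, these functions satisfy
$$\operatorname{av}(\varphi;y,\rho)\ge C_0\log\rho\tag{3}$$
with a uniform constant $C_0>0$.

A *model function* of a nonzero coherent ideal is a function
$$\sigma=\log\sum_{i,j}\chi_i^2|f_{ij}|^2\le-1.$$
Here the $\chi_i$ are smooth cutoffs with no common zero, and the $f_{ij}$ generate the ideal near $\operatorname{supp}\chi_i$. It is quasi-psh (cf. [DP, Lemma 2.1]), and $e^\sigma$ is smooth. Sums of model functions are model functions.

**Lemma 4.1.** *For each quasi-psh $u$ there is a model function $\sigma$ with $\operatorname{av}(u;y,\rho)\ge\sigma(y)+\frac1{100}\log\rho$.*

*Proof.* Take a model function of $\mathcal I(600u)$, so that $e^{\sigma-600u}$ is integrable. Jensen's inequality gives $\operatorname{av}(\sigma-600u)\le C-6\log\rho$. Also $\sigma(y)\le\operatorname{av}\sigma+C$. Use $\sigma/600\ge\sigma$ and subtract a constant from $\sigma$. ∎

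The next lemma replaces the bounded mass property.

**Lemma 4.2.** *For each model function $\sigma$ there is a constant $C$ such that, for all $L\ge1$ and all smooth $L\omega$-psh functions $\varphi\le0$,*
$$\int_{\{\varphi\ge L\sigma\}}(L\omega+dd^c\varphi)^3\le CL^3.$$

*Proof.* By scaling we may take $L=1$. Principalize the ideal by a modification $X'\to X$, blowing up an extra point if the ideal is trivial. On $X'$ we have $\sigma\ge A\min_j\sigma_j$ for some $A>0$. Here $\sigma_j=\log|s_j|^2\le-1$, and the $s_j$ define finitely many smooth surfaces $E_j$.

Let $\varphi_j$ be a regularized maximum of $\varphi$ and $A\sigma_j-2$, equal to the maximum wherever the two differ by at least $1$. It is smooth, and $A\sigma_j-2\le\varphi_j\le1$. Near each point of $\{\varphi\ge\sigma\}$ we have $\varphi=\varphi_j$ for some $j$.

Apply Gauduchon's theorem on $E_j$, extend the conformal factor, and rescale. This gives a Hermitian metric $\omega_j\ge\omega$ on $X'$, independent of $\varphi$, such that
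$$dd^c(\omega_j|_{E_j})=0,\qquad T:=\omega_j+dd^c\varphi_j\ge0 .$$
It suffices to bound $\int T^3$. By Stokes' theorem and the $L^1$ bound on $\varphi_j$,
$$\int T^3\le C+3\int\varphi_j\,T\wedge dd^c\omega_j .$$

Take coordinates with $E_j=\{z_1=0\}$, and put $T'=T_{2\bar2}+T_{3\bar3}$. The coefficient of $T_{1\bar1}$ in $T\wedge dd^c\omega_j$ vanishes on $E_j$. Moreover $|\varphi_j|\le C|z_1|^{-1/2}$. Hence
$$|\varphi_j\,T\wedge dd^c\omega_j|\le C|z_1|^{-1/2}\Big(|z_1|T_{1\bar1}+\sqrt{T_{1\bar1}T'}+T'\Big)\le C\big(T_{1\bar1}+|z_1|^{-1}T'\big).$$
Multiply by a cutoff and integrate by parts, using only the variables $z_2,z_3$ in the last term. The result is at most $C\int|z_1|^{-3/2}<\infty$. Away from $E_j$, the mass of $T$ is bounded by the $L^1$ bound on $\varphi_j$. ∎

Let $\mu$ be a smooth positive volume form of mass one, and let $\delta>0$. By nefness and (MA), we can solve $g^3=c\mu$ with $g=\theta+\delta\omega+dd^c\varphi>0$. Since $dd^c\omega^2=0$,
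$$c\ge\int(g^3-3\delta g^2\wedge\omega)=\alpha^3-3\delta^2\!\int\theta\wedge\omega^2-2\delta^3\!\int\omega^3 .$$
Put $v_0=\alpha^3/2$. For all small $\delta$, uniformly in $\mu$, we thus have a smooth $\varphi$ with
$$g=\theta+\delta\omega+dd^c\varphi>0,\qquad g^3\ge v_0\mu,\qquad\sup\varphi=0.\tag{4}$$
Let $dV$ be $\omega^3$ normalized to have mass one.

**Lemma 4.3 (positivity off a thin set).** *For each model function $\sigma$ there is $c>0$ with the following property. For every large integer $L$ there are a $\theta$-psh function $\varphi$ and a measurable function $h:X\to[0,1]$ such that*
$$\theta+dd^c\varphi\ge cL^{-3}h\,\omega,\qquad\int(1-h)e^{-L\sigma}dV\le1 .$$

*Proof.* Put $W=e^{-L\sigma}\ge e^L$. The functions $0\le h\le1$ with $\int(1-h)W\,dV\le1$ form a weak-$*$ compact convex set. Apply Lemma 2.1 to the set of currents dominating $cL^{-3}h\omega$ for some such $h$. It then suffices to find, for each Gauduchon form $\Omega$, such an $h$ with
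$$\int\theta\wedge\Omega\ge cL^{-3}\int h\,\omega\wedge\Omega.$$

Write $\omega\wedge\Omega=f\,dV$. Let $t>0$ be the least number with $\int_{\{f>tW\}}W\,dV\le1$. Then $\int_{\{f\ge tW\}}W\,dV\ge1$. Put
$$h=1_{\{f\le tW\}},\qquad f_1=\big(f^{-1}+(tW)^{-1}\big)^{-1},\qquad m=\int f_1\,dV,\qquad\mu=f_1\,dV/m .$$
The function $f_1$ is smooth and lies between $\frac12\min(f,tW)$ and $\min(f,tW)$. Therefore
$$m\ge t/2,\qquad \mu\le2W\,dV,\qquad m\mu\le\omega\wedge\Omega,\qquad 2m\ge\int h\,\omega\wedge\Omega.$$

Solve (4), and let $G=\{\varphi\ge(2L/a_0)\sigma\}$. Off $G$ we have $W\le e^{-L}e^{-a_0\varphi}$, so $\mu(G)\ge\frac12$ for large $L$. Lemma 4.2 gives $\int_Gg^2\wedge\omega\le CL^3$.

Since $\omega\le(\operatorname{tr}_g\omega)g$, we have $(g\wedge\Omega)(3g^2\wedge\omega)\ge g^3(\omega\wedge\Omega)$ pointwise. By Cauchy–Schwarz on $G$,
$$3CL^3\int(\theta+\delta\omega)\wedge\Omega\ \ge\ v_0\,m\,\mu(G)^2\ \ge\ \frac{v_0}{8}\int h\,\omega\wedge\Omega .$$
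Let $\delta\to0$. ∎

Let $V$ be the largest nonpositive $\theta$-psh function. Then $\sup V=0$.

**Lemma 4.4 (adding a pole).** *For each model function $\sigma$ and each $A\ge1$, there are $\kappa>0$ and a $\theta$-psh function $b\le0$ with*
$$b\le V+\kappa(\sigma-V/A)+C\quad\text{almost everywhere.}$$

*Proof.* We first approximate $V$ as in [Ber]. By (MA), solve
$$G_\delta^3=e^{V_\delta/\delta}\omega^3,\qquad G_\delta=\theta+2\delta\omega+dd^cV_\delta>0 .$$
The maximum principle gives $V_\delta\le C\delta$, hence $G_\delta^3\le C\omega^3$.

Let $\varphi\le0$ be $(\theta+\delta\omega)$-psh. At a maximum of $\varphi-V_\delta$ we have $G_\delta\ge\delta\omega$, so $V_\delta\ge3\delta\log\delta$ at that point. Hence
$$\varphi\le V_\delta+3\delta|\log\delta|\quad\text{on }X.\tag{5}$$
This applies to $\varphi=V$. Limits of $V_\delta$ are nonpositive and $\theta$-psh, so $V_\delta\to V$ in $L^1$.

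For $0<\kappa<1$ and $L>0$, put
$$\sigma_\delta=\log(e^\sigma+\delta),\qquad F=V_\delta+\kappa(\sigma_\delta-V_\delta/A),\qquad Q=\{\sigma_\delta\le-L,\ V_\delta\ge A\sigma_\delta\}.$$
For a suitable uniform $C$, the form $D_\delta=C\omega+dd^c\sigma_\delta$ is positive and
$$\theta+\delta\omega+dd^cF\le G_\delta+\kappa D_\delta .$$
For small $\delta$, the function $V_\delta+\sigma_\delta$ is nonpositive, and it is at least $(A+1)\sigma$ on $Q$. Lemma 4.2 gives
$$\int_Q(G_\delta+\kappa D_\delta)^3\le\int_QG_\delta^3+\kappa\int_Q(G_\delta+D_\delta)^3\le C\int_{\{\sigma\le-L\}}dV+C_A\kappa .$$
Fix $L$ and $\kappa$, independently of $\delta$, so that this is less than $v_0$.

Since $Q$ is compact, we can choose $\mu$ in (4) with $v_0\mu>(G_\delta+\kappa D_\delta)^3$ on $Q$. Let $\varphi_\delta$ be the solution. At a maximum of $\varphi_\delta-F$ we have $g\le G_\delta+\kappa D_\delta$, so this point is not in $Q$. Off $Q$, (5) gives $\varphi_\delta-F\le L+2$. Hence $\varphi_\delta\le F+L+2$ on $X$. Take for $b$ a subsequential limit as $\delta\to0$. ∎

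## 5. Regularization with exponentially small loss

We use Kiselman's attenuation of singularities, with suprema taken over convex bodies in the tangent spaces (compare [Dem]). The bodies will be built by iterating the regularization itself. The first lemma is a duality argument familiar from complex interpolation.

**Lemma 5.1.** *Let $D\subset\mathbb C^k$ be open. Let $H_x$, for $x\in D$, be norms on $(\mathbb C^n)^*$ such that $\log H$ is psh on $D\times(\mathbb C^n)^*$. Let $B_x\subset\mathbb C^n$ be the closed dual unit balls. If $u$ is psh near $\{(x,v):v\in B_x\}$, then $\Psi(x)=\max_{v\in B_x}u(x,v)$ is psh.*

*Proof.* The family $B_x$ is locally bounded and has closed graph, so $\Psi$ is upper semicontinuous.

Take a small affine disc $x(\zeta)$, $|\zeta|\le1$, and $v_*\in B_{x(0)}$. Integrals below are averages over the unit circle. For every polynomial $\xi(\zeta)$ with values in $(\mathbb C^n)^*$,
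$$|\xi(0)v_*|\le H_{x(0)}(\xi(0))\le\int H_{x(\zeta)}(\xi(\zeta)).$$
By Hahn–Banach in $L^1$, there is a bounded measurable $v(\zeta)\in B_{x(\zeta)}$ on the circle with $\int\xi v=\xi(0)v_*$ for all such $\xi$.

Thus $v$ is the boundary value of a bounded holomorphic map with $v(0)=v_*$. Its image lies in a small convex neighbourhood of $B_{x(0)}$. Therefore
$$u(x(0),v_*)\le\int u(x(\zeta),v(\zeta))\le\int\Psi(x(\zeta)).\qquad∎$$

### 5.1. Fixed data

Take $N,\psi,w_1,\gamma_1$ from Proposition 3.1. Let $\sigma$ be given by Lemma 4.1 for $\psi+w_1$. Both summands are nonpositive, so the estimate holds for each separately.

Apply Lemma 4.4 to $\sigma$, with $A$ so large that $201C_0/A\le\frac1{100}$. Put
$$k=201/\kappa,\qquad b_0=kb,\qquad w_0=w_1+kV,\qquad\gamma=\gamma_1+k\theta .$$
Then $w_0\le0$ is $\gamma$-psh, $b_0\le0$ is $(\gamma-\gamma_1)$-psh, and almost everywhere
$$b_0\le w_0+201\sigma-w_1-201V/A+C.\tag{6}$$

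Let $\sigma'$ be given by Lemma 4.1 for $b_0+w_0$. Adding $100\sigma$, we may assume $\sigma'\le100\sigma$. Put $X^\circ=\{\sigma'>-\infty\}$.

Let $\ell$ be a large integer, and put $\eta=e^{-3\ell/4}$. **From now on, constants depend only on the fixed data.** In particular they do not depend on $\ell$, or on the number $\varepsilon$ and the frame defined next.

### 5.2. Frames

For $\varepsilon>0$, put $\Gamma=\frac43\gamma+\varepsilon\omega$ and $\Gamma^+=\Gamma+\varepsilon\omega$. An *$\varepsilon$-frame* consists of norms $H_x$ on $T_x^*X$ for $x\in X^\circ$, and locally bounded functions $q,w$ on $X^\circ$ with $w$ bounded above, such that:

* **(a)** $e^{q/4}|\xi|\le H(\xi)\le|\xi|$;
* **(b)** $4(\sigma'-\ell)\le q\le100\sigma-\ell$;
* **(c)** $w$ and $w+q+\log H$ are $\Gamma$-psh, and $w+q$ is $(\Gamma-\gamma_1)$-psh.

For large $\varepsilon$, one frame is given by $H=|\cdot|$, $q=100\sigma-\ell$ and $w=0$.

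Given a frame, let $B_x\subset T_xX$ be the dual unit ball of $e^{q(x)}H_x$. It contains the ball of radius $e^{5q/4}$ and lies in the ball of radius $e^q$. In a chart $U\Subset\tilde U$, for $x\in U\cap X^\circ$ and $\lambda>0$, define
$$M_tu(x)=\max_{x+e^tB_x}u,\qquad K_\lambda u(x)=\inf_{t\le0}\big(M_tu(x)-\lambda t\big).$$
If $u$ is psh, then $M_tu(x)$ is convex and nondecreasing in $t$, because $B_x$ is balanced. We need four further properties.

**(R1) Positivity.** *If $u$ is psh on $\tilde U$, then $K_\lambda u+\lambda w$ is $\lambda\Gamma^+$-psh or identically $-\infty$. The same holds if $u$ is psh on $\tilde U\times\mathbb C^3$, with the second variable treated as a parameter.*

Choose a smooth $P$ with $dd^cP=\frac43\gamma+\varepsilon\,dd^c|z|^2$, so that $\Gamma\le dd^cP\le\Gamma^+$. Put $\hat w=w+P$. By (c), over a small ball in $X^\circ$ the domain $\{(x,\tau):\operatorname{Re}\tau+\hat w(x)<0\}$ is pseudoconvex, and the norms $e^{\operatorname{Re}\tau+\hat w+q}H$ have psh logarithm.

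By Lemma 5.1, $M_{\operatorname{Re}\tau+\hat w(x)}u(x)-\lambda\operatorname{Re}\tau$ is psh on this domain. It does not depend on $\operatorname{Im}\tau$, so Kiselman's minimum principle [Kis] says that its infimum over $\tau$ is psh or identically $-\infty$. This infimum is $K_\lambda u+\lambda\hat w$.

**(R2) Change of chart.** *For $t\le0$, the set $x+e^{t-C\eta}B_x$ of one chart lies in the set $x+e^tB_x$ of any other. Hence $K_\lambda u$ changes by at most $C\lambda\eta$ from one chart to another.*

Indeed, a change of chart introduces an error $O(e^{2t+2q})$, and $e^{2t+2q}\le\eta\,e^{t+5q/4}$. Note also that $K_\lambda(u+p)-p=K_\lambda u+O(\eta)$ for a fixed smooth $p$, and likewise for $M_0$.

**(R3) Slopes.** *Suppose $u\le C$ is psh and $M_0u(x)\ge\lambda q(x)-C$. For large $\ell$, the function $t\mapsto M_tu(x)$ has slope at most $2\lambda$ on $t\le1$. In particular $K_{2\lambda}u(x)=M_0u(x)$.*

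This function is convex and is bounded by $C$ up to $t=|q|-C$. So the slope is at most $(\lambda|q|+2C)/(|q|-C-1)$, and $|q|\ge\ell$.

**(R4) Gluing (Richberg).** *Suppose $f_i+\lambda w$ is $\Theta$-psh on $U_i\cap X^\circ$, and $f_i-f_j=O(\eta)$ on overlaps. Then there is a function $f=f_i+O(\eta)$ on $X^\circ$ such that $f+\lambda w$ is $(\Theta+C\eta\omega)$-psh.*

Fix $\chi_i\in C_c^\infty(U_i,[0,1])$ with $\max_i\chi_i=1$, and take $f=\max_i(f_i+C\eta\chi_i)$. Near $\partial U_i$ the $i$-th term does not realize the maximum. The same construction glues logarithms of norms on $T^*X$, since a maximum of norms is a norm.

### 5.3. Improving a frame

**Proposition 5.2.** *For large $\ell$, if an $\varepsilon$-frame exists, then a $(\frac34\varepsilon+C\eta)$-frame exists. Consequently there is an $\varepsilon$-frame with $\varepsilon\le5C\eta$.*

*Proof.* **Step 1: the functions.** Let $u$ be $b_0$ or $w_0$. Averaging over a ball inscribed in $x+e^tB_x$ gives $M_tu\ge\sigma'+\frac1{100}(t+\frac54q)-C$. So for $\lambda\ge\frac1{100}$,
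$$\sigma'+q/80-C\le K_\lambda u\le0.\tag{7}$$
Apply (R1) after adding local potentials of $\gamma$ or $\gamma-\gamma_1$. Subtract these potentials again, and glue by (R2) and (R4). We obtain locally bounded functions
$$\tilde w=K_{1/8}w_0+O(\eta),\qquad\tilde b=K_{1/16}b_0+O(\eta)$$
such that
$$\begin{aligned}\tilde w+\tfrac18w&\ \text{ is }\ (\gamma+\tfrac18\Gamma^++C\eta\omega)\text{-psh},\\ \tilde b+\tfrac18w&\ \text{ is }\ (\gamma-\gamma_1+\tfrac18\Gamma^++C\eta\omega)\text{-psh}.\end{aligned}\tag{8}$$
In the second line we have added one more copy of $\frac1{16}w$.

Next we compare $\tilde b$ with $\tilde w$. Since $e^\sigma$ is Lipschitz, (b) gives $\sigma=\sigma(x)+O(1)$ on $x+B_x$. Let $t\le0$ and $y\in x+e^{t-1}B_x$. For a small fixed $c>0$, the ball with centre $y$ and radius $\rho=c\,e^{t+5q/4}$ lies in $x+e^tB_x$.

Average (6) over this ball. Using the choice of $\sigma$ for $w_1$, and (3) for $V$, we get
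$$M_{t-1}b_0\le M_tw_0+200\sigma+\tfrac1{50}\big(|t|+\tfrac54|q|\big)+C .$$
Add $\frac1{16}|t-1|$ and take the infimum over $t\le0$. Since $\frac1{16}+\frac1{50}<\frac18$,
$$\tilde b-\tilde w\le200\sigma-q/40+C.\tag{9}$$

**Step 2: the norms.** In the chart $U_i$, let $p$ be a potential of $\gamma_1$, and regard $\xi$ as a constant covector. Put
$$\log H_i(x,\xi)=M_0\big(\log N(\xi)+p\big)(x)-p(x).$$
For $|\xi|=1$, the lower bound on $N$ and (b) give
$$\log H_i\ge\sigma+q/80-C\ge q/32-C.\tag{10}$$
Thus $H_i$ is a norm, and (R3) applies with $\lambda=\frac1{32}$. By (R1), $\log H_i+\frac1{16}w$ is $(\gamma_1+\frac1{16}\Gamma^+)$-psh.

On overlaps, $\log H_i-\log H_j=O(\eta)$. The change of the sets $x+B_x$ is controlled by (R2) and (R3). The two constant extensions of $\xi$ differ by $O(e^q|\xi|)$, which is $O(\eta H_i)$ by (10).

By (R4) we obtain norms $H'$ such that
$$\log H'+\tfrac1{16}w\ \text{ is }\ (\gamma_1+\tfrac1{16}\Gamma^++C\eta\omega)\text{-psh}.\tag{11}$$
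For large $\ell$, (10) and $N\le\frac12|\cdot|$ give $e^{q/16}|\xi|\le H'(\xi)\le|\xi|$.

**Step 3: the new frame.** Put
$$w'=\tfrac12w+\tfrac12\big(\tilde w+\tfrac18w\big)+\tfrac1{16}w,\qquad q'=\tfrac12(q+\tilde b-\tilde w)-\ell .$$
Both are locally bounded, and $w'$ is bounded above. By (9) and (7), for large $\ell$,
$$q'\le\tfrac{39}{80}q+100\sigma-\ell+C\le\tfrac14q+100\sigma-\ell,$$
$$q'\ge\tfrac{81}{160}q+\tfrac12\sigma'-\ell-C\ge4(\sigma'-\ell).$$
This proves (b). It also proves (a), because $q'/4\le q/16$.

By (8), $w'$ is psh with respect to
$$\Gamma':=\tfrac12\Gamma+\tfrac12\gamma+\tfrac18\Gamma^++C\eta\omega=\tfrac43\gamma+\big(\tfrac34\varepsilon+C\eta\big)\omega .$$
Furthermore,
$$w'+q'=\tfrac12(w+q)+\tfrac12\big(\tilde b+\tfrac18w\big)+\tfrac1{16}w-\ell .$$
By (8) this function is $(\Gamma'-\gamma_1)$-psh. Add $\log H'$ and combine it with the term $\frac1{16}w$ using (11). This shows that $w'+q'+\log H'$ is $\Gamma'$-psh, which proves (c).

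The last assertion follows by iterating finitely many times. ∎

## 6. Proof of Theorem A

Fix a large $\ell$ and a frame with $\varepsilon=O(\eta)$. Apply Lemma 4.3 to $\sigma'$ with $L=50(\ell+1)$, and normalize $\sup\varphi=0$. In a chart, let $p$ be a potential of $\theta$ and put $\hat\varphi=\varphi+p$. Then
$$dd^c\hat\varphi\ge a\,h\,dd^c|z|^2,\qquad a=c\,\ell^{-3},$$
where $c>0$ is independent of $\ell$.

**Step 1: removing the thin set in a chart.** Let $\chi$ be a radial mollifier supported in the unit ball. Put
$$\Phi(y,\zeta)=\int\hat\varphi(y+\zeta v)\chi(v)\,dv,\qquad r=e^{8(\sigma'-\ell)+C|z|^2},\qquad\varphi_1(y)=\Phi(y,r(y)),$$
where $C$ is chosen so that $\log r$ is psh.

For $y\in X^\circ$, we have $L\sigma'\le50(\sigma'(y)-\ell)+C$ on the ball of radius $r(y)$ about $y$. Hence
$$\operatorname{av}(1-h;y,r(y))\le C\,r(y)^{-6}e^{50(\sigma'(y)-\ell)}\le Ce^{-2\ell}.$$
So at $(y,r(y))$, the Levi form of $\Phi$ in a direction $(Y,Z)$ is at least
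$$a\int h(y+rv)\,|Y+Zv|^2\chi(v)\,dv\ \ge\ a\Big(|Y|^2+c_1|Z|^2-Ce^{-2\ell}(|Y|^2+|Z|^2)\Big)\ \ge\ \tfrac a2|Y|^2 ,$$
where $c_1=\int|v|^2\chi\,dv$.

The function $\Phi$ depends on $\zeta$ only through $\log|\zeta|$, and is nondecreasing in that variable. Since $\log r$ is psh, the chain rule shows that
$$u=\varphi_1-\tfrac a2|z|^2$$
is psh on $\tilde U\cap X^\circ$. It is bounded above, so it extends to a psh function on $\tilde U$. We extend $\varphi_1$ accordingly, and $\varphi_1\ge\hat\varphi$.

**Step 2: comparison with $\varphi$.** Let $y\in x+2B_x$. By (b) and the Lipschitz continuity of $e^{\sigma'}$, we have $e^{\sigma'(y)-\ell}\le Ce^{q(x)/4}$. Hence $r(y)\le Ce^{2q(x)}$, and so
$$M_0\hat\varphi\le M_0\varphi_1\le M_{C\eta}\hat\varphi .$$
By (3), both $\hat\varphi$ and $u$ satisfy the hypothesis of (R3) with $\lambda=2C_0$. Put $\Lambda=4C_0$. Then $K_\Lambda u=M_0u$ and $K_\Lambda\hat\varphi=M_0\hat\varphi$, and the slope bound gives $M_0\varphi_1=M_0\hat\varphi+O(\eta)$. Therefore, in the chart $U_i$,
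$$f_i:=K_\Lambda u+\tfrac a2|z|^2-p=K_\Lambda\varphi+O(\eta).$$

**Step 3: gluing.** By (R2), $f_i-f_j=O(\eta)$. By (R1), $f_i+\Lambda w$ is $(\theta+\Lambda\Gamma^+-\frac a2\omega)$-psh. Now (R4) gives a function $f$ on $X^\circ$ with
$$\theta+\tfrac43\Lambda\gamma+dd^c(f+\Lambda w)\ \ge\ \Big(\tfrac c2\,\ell^{-3}-Ce^{-3\ell/4}\Big)\omega .$$
The coefficient is positive for large $\ell$. The function $f+\Lambda w$ is bounded above, so it extends across the analytic set $X\setminus X^\circ$ with the same inequality. Since $\theta$ and $\gamma$ are closed, $X$ carries a Kähler current.

Finally we use two theorems of Demailly and Păun.

* A compact complex manifold with a Kähler current has a Kähler modification $\pi:X'\to X$ [DP, Thm. 3.4].
* On a compact Kähler manifold, a nef class with positive top self-intersection contains a Kähler current [DP, Thm. 0.5].

The second applies to $\pi^*\alpha$. Pushing forward gives a Kähler current in $\alpha$. ∎

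## 7. Proof of Theorem B

By Theorem A, $X$ has a Kähler modification in both cases. Pushing forward preserves Kähler currents and $\int T_{ac}^n$, so we may assume that $X$ is Kähler. By continuity of the volume [Bou], we may also assume that $\alpha$ and $\beta$ are Kähler classes. The argument is modelled on the proof of Diskant's inequality in [BFJ].

Put $f(t)=\operatorname{Vol}(\alpha-t\beta)$. Wherever $f(t)>0$, [Tos, Cor. 1.2] gives
$$f'(t)=-n\,\langle(\alpha-t\beta)^{n-1}\rangle\cdot\beta .$$
The movable product $\langle(\alpha-t\beta)^{n-1}\rangle\cdot\beta$ is the supremum of $P^{n-1}\beta$ over decompositions $\alpha-t\beta=P+[E]$ on Kähler modifications, with $P$ nef and $E$ effective [BDPP, §3]. The Khovanskii–Teissier inequalities give
$$(P^{n-1}\beta)\,s_1^{n-2}\le(P\alpha^{n-2}\beta)^{n-1}\le(s_1-ts_2)_+^{n-1}.$$
Thus $f'(t)\ge-ns_1(1-ts_2/s_1)_+^{n-1}$. Integrating from $0$ to $1$, or to the first zero of $f$ if that comes earlier, proves (2).

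For optimality, blow up a point of $\mathbb P^n$. Let $H$ be the hyperplane class and $E$ the exceptional divisor. Take $\alpha=aH-eE$ and $\beta=bH$, with $0\le e<a$ and $b>0$. Then
$$(s_0,s_1,s_2)=(a^n-e^n,\ a^{n-1}b,\ a^{n-2}b^2),$$
and every positive triple with $s_0s_2\le s_1^2$ arises in this way. The middle term of (2) equals $(a-b)_+^n-e^n$, whose positive part is $\operatorname{Vol}(\alpha-\beta)$. ∎
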